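\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsthm,amsmath,amsfonts,amssymb,mathtools,enumerate}
\usepackage{hyperref}
\usepackage[margin=1.25in]{geometry}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\EE}{\mathbb E}
\newcommand{\RR}{\mathbb R}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\cX}{\mathcal X}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cG}{\mathcal G}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cV}{\mathcal V}
\newcommand{\bz}{\mathbf z}
\newcommand{\ii}{\mathrm i}
\newcommand{\op}{\mathrm{op}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
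\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Err}{Err}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\sign}{sign}

\title{A quadratic lower bound for lattice packing in arbitrary norms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the unit ball of every $d$-dimensional real normed space has a lattice packing of density at least
\[\frac{cd^2}{2^d},\]
where $c>0$ is an absolute constant. This extends Klartag's theorem from the Euclidean norm to all norms. It gains a factor of order $d/\log d$ over Schildkraut's bound for translative packings, and a factor of order $d$ over Schmidt's bound for lattice packings. The packing is obtained by applying a small linear map to a random lattice.
\end{abstract}

\maketitle

\section{Introduction}

For a convex body $K\subset\RR^d$, let $\delta_T(K)$ be the largest density of a packing by translates of $K$, and let $\delta_L(K)\le\delta_T(K)$ be the largest density of such a packing whose centers form a lattice. When $K$ is centrally symmetric, the Minkowski--Hlawka theorem \cite{Hlawka} gives $\delta_L(K)\ge2^{-d}$. For the Euclidean ball, Rogers \cite{Rogers47} gained a factor of order $d$ in 1947, and Campos, Jenssen, Michelen, and Sahasrabudhe \cite{CJMS} gained a further factor of order $\log d$ with packings that are not lattices. In 2025 Klartag \cite{Klartag25} constructed lattice sphere packings of density $cd^22^{-d}$. Cyclotomic symmetries, used earlier by Venkatesh \cite{Venkatesh}, raise this to $cd^2\log\log d\cdot2^{-d}$. This was shown by Abuya, Gargava, and Zhao \cite{AGZ} for infinitely many $d$, and by Gargava, Gr\"obner, and Simkin \cite{GGS} for all large $d$.

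Less is known for other norms. Schmidt \cite{Schmidt58} proved in 1958 that $\delta_L(K)\ge cd2^{-d}$ for every centrally symmetric $K$, and the constant was improved in \cite{Rogers58,Schmidt63}. Schildkraut \cite{Schildkraut} extended the method of \cite{CJMS} to obtain $\delta_T(K)\ge(1-o(1))d\log d/2^{d+1}$. To our knowledge these are the best general bounds for the two quantities. We improve both, by showing that Klartag's bound holds in every norm.

\begin{theorem}\label{thm:main}
There is an absolute constant $c>0$ such that every centrally symmetric convex body $K\subset\RR^d$ satisfies
\[\delta_T(K)\ge\delta_L(K)\ge\frac{cd^2}{2^d}.\]
\end{theorem}

We do not recover the additional factor $\log\log d$ known for the Euclidean ball. It comes from symmetries that a general body lacks, and we do not know whether $d^2$ can be replaced by a larger order of growth for all $K$. The order $d^2$ is optimal in the perturbation theorem from which we deduce Theorem~\ref{thm:main}; see Remark~\ref{rmk:sharp}.

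As in \cite{Schildkraut}, passing to the difference body removes the symmetry hypothesis, at an exponential cost.

\begin{corollary}\label{cor:main}
There is an absolute constant $c>0$ such that every convex body $K\subset\RR^d$ satisfies $\delta_L(K)\ge cd^{5/2}4^{-d}$.
\end{corollary}

Our starting point is taken from \cite{Klartag25}: a linear map has $d^2$ parameters, so it should be able to clear about $d^2$ points of a random lattice out of $K$. Klartag runs a Brownian motion in the space of ellipsoids, and uses the fact that avoiding a point is a linear condition on a quadratic form. We work instead with supporting hyperplanes of $K$, and solve the resulting linear inequalities by an explicit iteration. The inequalities resemble those of the spherical perceptron, and the iteration is inspired by cavity and message-passing methods \cite{Bolthausen,ES}.

The iteration is easiest to analyze when the lattice is replaced by a Poisson process. The comparison between the two goes back to Rogers \cite{Rogers56} and Schmidt \cite{Schmidt58}; see also \cite{Klartag26}. It cannot be used directly, because in a set of volume $d^2$ the lattice points satisfy many linear relations. However, the correlation functions still nearly agree up to order $d^{0.92}$, and we design the iteration so that this is enough. To prove that it is enough we combine Fourier and Taylor expansions, a technique used in the study of bounded independence \cite{KNW}. The geometric input consists of known estimates for log-concave measures, listed in Section~\ref{sec:geom}.

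\subsection{Special cases}

\subsubsection*{\texorpdfstring{$\ell_p$}{lp}-balls}
For fixed $p>2$, Elkies, Odlyzko, and Rush \cite{EOR} found packings exponentially denser than $2^{-d}$. For $1\le p<2$, which includes the cross-polytope, the best bound we know of is that of \cite{Schildkraut}; see \cite{XG} for earlier work. Theorem~\ref{thm:main} improves it by a factor of order $d/\log d$.

\subsubsection*{Regular simplex}
Corollary~\ref{cor:main} gives lattice packings of the simplex of density $cd^{5/2}4^{-d}$. The translative packings of \cite{Schildkraut} have density of order $d^{3/2}\log d\cdot4^{-d}$.

\section{Outline and proof sketch}\label{sec:outline}

Here we describe the construction, state three intermediate results, and deduce Theorem~\ref{thm:main} and Corollary~\ref{cor:main} from them.

Throughout, $\eps>0$ is a sufficiently small absolute constant and $d$ is sufficiently large in terms of $\eps$. The letters $c,C$ denote positive absolute constants that do not depend on $\eps$, and all $o(\cdot)$ terms are uniform in $K$. Logarithms are natural. Matrices carry the Hilbert--Schmidt inner product and norm $|\cdot|$, and $B_2$ is the Euclidean unit ball.

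The body $K$ is symmetric about the origin. Let $\mu$ be Lebesgue measure, normalized so that
\[\mu(K)=V:=\eps^2d^2,\]
and let $L$ be a Haar-random lattice of $\mu$-covolume $1$. By Siegel's theorem \cite{Siegel}, the expected number of nonzero points of $L$ in a Borel set is the measure of that set. In particular, we may disregard any fixed set of measure $o(1)$.

\subsection{Construction of the packing}
We proceed in three steps.
\begin{enumerate}
\item Put $K$ in a position where its normals are well spread. Each lattice point $x$ then imposes a linear inequality $\tau(x)+\ip\beta{\phi_x}>0$ on an unknown matrix $\beta$. Here $\tau$ is the signed distance to $K$, the matrix $\phi_x$ has norm about $1$, and $\ip{\phi_x}{\phi_{x'}}$ has root mean square $O(1/d)$.
\item Push each point $x$ that lies in or near $K$ outwards, by adding a multiple of $\phi_x$ to $\beta$. There are about $V$ such points, so together they disturb any other point by about $\sqrt V/d=\eps$.
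\item Cancel the unusually large disturbances by further pushes, and repeat about $\log\log d$ times.
\end{enumerate}
After rescaling $\beta$, this produces the matrix $A$ in the following theorem.

\begin{theorem}\label{thm:repair}
Every origin-symmetric convex body in $\RR^d$ has a linear image $K$ for which, with probability $1-o(1)$, there is a matrix $A$ satisfying
\[|A|\le\tfrac12,\qquad|\tr A|\le\tfrac14,\qquad(I+A)L\cap K=\{0\}.\]
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Small $d$ are covered by the Minkowski--Hlawka theorem. For large $d$, the matrix $I+A$ is invertible, and the AM--GM inequality for its singular values gives $|\det(I+A)|\le\exp(\tr A+|A|^2/2)\le2$. The translates of $K/2$ by $(I+A)L$ are disjoint and have density at least $V/2^{d+1}$. Finally, $\delta_L$ is invariant under linear maps.
\end{proof}

\subsection{Structure of the proof}
Let $h_K$ be the support function of $K$, and let
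\[\tau(x)=\max_{|\theta|=1}\big(\ip x\theta-h_K(\theta)\big)\]
be the signed Euclidean distance to $\partial K$. This function is even and convex, and $K=\{\tau\le0\}$. For almost every $x$ the maximizer is unique and equals $\nu(x):=\nabla\tau(x)$. Put
\[\psi(t)=\max(t/2,2t),\qquad w(x)=e^{-\psi(\tau(x))},\qquad\pi=\frac{w\mu}{\int w\,d\mu}.\]
Then $\pi$ is an even log-concave probability measure. Let $\Sigma$ be its covariance matrix, and write $y=y(x)=\Sigma^{-1/2}x$. Set $\ell=\sqrt{\log d}$ and $T=\lceil d^{2/3}\rceil$. Our first ingredient is geometric.

\begin{proposition}\label{prop:geom}
After applying an invertible linear map to $K$, we can find a subspace $H\subset\RR^{d\times d}$ with the following properties. Here $\phi_x$ denotes the orthogonal projection of $d^{-1/2}\nu(x)y(x)^{\mathsf T}$ onto $H$.
\begin{enumerate}[\rm(i)]
\item We have $\mu\{\tau\le t\}\le Ve^{t+1}$ for all $t\in\RR$. Also, $\int w\,d\mu\le9V$ and $\|\Sigma^{-1/2}\|_\op\le9/\sqrt d$.
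\item For each unit $\Theta\in H$, $\int\ip\Theta{\phi_x}^2d\pi\le C/d^2$ and $\int\exp\big(c\sqrt d\,|\ip\Theta{\phi_x}|\big)d\pi\le2$.
\item We have $\frac18\le|\phi_x|^2\le4$ outside a set of $\pi$-measure at most $\exp(-d^{1/3})$.
\item For $t\ge0$, $\pi\{|y|>C(\sqrt d+t)\}\le e^{-3t-\sqrt d}$.
\item There is a set $\cN\subset CTB_2$ of at most $e^{CT}$ points such that $D=\conv(\cN\cup-\cN)+d^{0.6}B_2$ satisfies $\pi\{y\notin(t/T)D\}\le e^{-3t}$ for all $t\ge T$.
\end{enumerate}
\end{proposition}

Fix this position. By (i),
\begin{equation}\label{eq:mupi}
\mu\le9Ve^{2t}\pi\quad\text{on }\{\tau\le t\},\text{ for each }t\ge0.
\end{equation}
To choose one point from each pair $\pm x$ we restrict to a half-space, and define
\[\cZ=\{x:x_1>0,\ \tau(x)\le T\},\qquad\cX=\big\{x\in\cZ:-3\log d\le\tau(x)\le\ell,\ \tfrac18\le|\phi_x|^2\le4\big\}.\]
Then $\mu(\cX)\le d^3$ and $\mu(\cZ)\le e^{o(d)}$. Our second ingredient describes the distribution of $L\cap\cX$.

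\begin{definition}
Let $\QQ$ be a finite measure on the finite subsets $\omega$ of $\cX$. Write $\omega^{(r)}$ for the set of ordered $r$-tuples of distinct points of $\omega$, and define a measure on $\cX^r$ by $\QQ^{(r)}(E)=\int\#(E\cap\omega^{(r)})\,d\QQ(\omega)$. In particular, $\QQ^{(0)}$ is the total mass of $\QQ$. We call $\QQ$ \emph{$k$-dominated} if $\QQ^{(r)}\le\mu^r$ for $0\le r\le k$, and we then put
\[\eta_k(\QQ)=\sum_{r=0}^k\big(\mu^r-\QQ^{(r)}\big)(\cX^r).\]
From now on $k=\lceil d^{0.92}\rceil$. We call $\QQ$ \emph{nearly Poisson} if it is $k$-dominated and $\eta_k(\QQ)\le e^{-d/20}$.
\end{definition}

\begin{lemma}\label{lem:lattice}
There is an event $\cG$ such that the law of $L\cap\cX$, restricted to $\cG$, is nearly Poisson. In particular $\Pr(\cG)=1-o(1)$. Moreover, there are measures $\QQ_x$ for $x\in\cZ$, nearly Poisson for all $x$ outside a set of measure $o(1)$, such that for all $\Psi\ge0$,
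\[\EE\Big[1_\cG\sum_{x\in L\cap\cZ}\Psi\big(x,(L\cap\cX)\setminus\{x\}\big)\Big]=\int_\cZ\int\Psi(x,\omega)\,d\QQ_x(\omega)\,d\mu(x).\]
\end{lemma}

The third ingredient carries out steps (2) and (3).

\begin{proposition}\label{prop:beta}
There is a randomized rule assigning a matrix $\beta(\omega)\in H$ to each finite $\omega\subset\cX$, such that the following hold for every nearly Poisson $\QQ$.
\begin{enumerate}[\rm(a)]
\item For each matrix $\Theta$ and $2\le q\le d^{0.9}$, $\QQ\big\{|\ip{\beta(\omega)}\Theta|>C\eps\sqrt q\,|\Theta|\big\}\le e^{-q}$.
\item For each $x\in\cX$, $\QQ\big\{\tau(x)+\ip{\beta(\omega\cup\{x\})}{\phi_x}\le0\big\}\le d^{-5}$.
\end{enumerate}
The probabilities include the randomness of the rule.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:repair}]
Let $\beta=\beta(L\cap\cX)$ and $A=d^{-1/2}\beta\Sigma^{-1/2}$. By convexity, and since $\beta\in H$,
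\[\tau(x+Ax)\ge\tau(x)+\ip{\nu(x)}{Ax}=\tau(x)+\ip\beta{\phi_x}.\]
Call $x$ \emph{bad} if the right side is at most $0$. It suffices to show that, with probability $1-o(1)$, the matrix $A$ obeys the stated bounds and no $x\in L$ with $x_1>0$ is bad. We work on the event $\cG$.

\emph{The size of $A$.} Put $q=d^{0.9}$. Split the coordinates into $n\le Cd^{0.1}$ groups of size at most $q/10$, with coordinate projections $P_1,\dots,P_n$. The unit sphere of each group has a $\frac14$-net of size at most $9^{q/10}$. Apply Proposition~\ref{prop:beta}(a) to $\Theta=\Sigma^{-1/2}$, and to all $\Theta=uv^{\mathsf T}$ with $u$ in one of the nets and $v$ in one of the nets or in $\cN$. There are $o(e^q)$ such matrices. So, with probability $1-o(1)$, for all $i,j$ and all $v\in\cN$,
\[|\ip\beta{\Sigma^{-1/2}}|\le C\eps\sqrt q,\qquad\|P_i\beta P_j\|_\op\le C\eps\sqrt q,\qquad|P_i\beta v|\le C\eps\sqrt q\,T.\]
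Summing over the groups gives $|\beta|\le C\eps nq\le C\eps d$, $\|\beta\|_\op\le Cd^{0.55}$, and $|\beta v|\le C\eps\sqrt d\,T$ for $v\in\cN$. Hence $|A|\le C\eps$, $|\tr A|=o(1)$, and
\begin{equation}\label{eq:onD}
\sup_{v\in D}|\beta v|\le C\eps\sqrt d\,T+Cd^{1.15}\le\tfrac12\sqrt d\,T.
\end{equation}

\emph{Points with $\tau\le\ell$.} By (i), (iii), and \eqref{eq:mupi}, those outside $\cX$ form a set of measure $o(1)$. Disregard the exceptional set of Lemma~\ref{lem:lattice}. By that lemma and Proposition~\ref{prop:beta}(b), the expected number of bad lattice points in $\cX$ is at most $d^{-5}\mu(\cX)=o(1)$.

\emph{Points with $\ell<\tau\le T$.} Let $t=\lceil\tau(x)\rceil$. By (iv) and \eqref{eq:mupi}, we may disregard the points with $|y|>C(\sqrt d+t)$. The others satisfy $|\phi_x|\le C(1+t/\sqrt d)$. With $q=4(t+\log d)$ we have $C\eps\sqrt q\,|\phi_x|<t-1$, because $\sqrt q\le\min(4t,\sqrt d)$ and $\eps$ is small. Applying Proposition~\ref{prop:beta}(a) to $\QQ_x$, we find that the expected number of bad points in this range is at most $\sum_{t\ge1}Ve^{t+1}e^{-4t}d^{-4}=o(1)$.

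\emph{Points with $\tau>T$.} Again let $t=\lceil\tau(x)\rceil$. By (v) and \eqref{eq:mupi}, the points with $y\notin(t/T)D$ form a set of measure at most $\sum_{t>T}9Ve^{-t}=o(1)$. For the others, \eqref{eq:onD} gives $|\ip\beta{\phi_x}|\le|\beta y|/\sqrt d\le t/2<\tau(x)$.
\end{proof}

\begin{remark}\label{rmk:sharp}
For $K=B_2$, the conclusion of Theorem~\ref{thm:repair} fails once $V/d^2$ exceeds a large constant. Let $A$ be as in the theorem and let $S=A+A^{\mathsf T}+A^{\mathsf T}A$, so that $\tr S\le1$ and $|S|\le2$. Let $x_1,\dots,x_n$ be the nonzero points of $L$ in $(1-1/d)B_2$, and put $u_i=x_i/|x_i|$. Since $|x_i+Ax_i|>1$, we have $\ip{Su_i}{u_i}\ge2/d$. Summing gives
\[n/d\le2\Big|\sum_i\big(u_iu_i^{\mathsf T}-I/d\big)\Big|.\]
Rogers's formula \cite{Rogers55} gives $\Var\sum_{x\in L\setminus0}f(x)\le C\int f^2d\mu$ for $d\ge3$. So, for large $V$, with probability at least $\frac12$ we have $n\ge V/8$ and the right side is at most $C\sqrt V$. This forces $V\le Cd^2$.
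\end{remark}

\subsection{Non-symmetric sets}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
The bodies $K$ and $K'=(K-K)/2$ have the same difference body, and therefore the same packing lattices. The Rogers--Shephard inequality \cite{RS} states that $\vol(K-K)\le\binom{2d}d\vol K$. Thus
\[\delta_L(K)=\frac{\vol K}{\vol K'}\,\delta_L(K')\ge cd^2\binom{2d}d^{-1}\ge cd^{5/2}4^{-d}.\qedhere\]
\end{proof}

\section{Positioning the body: Proof of Proposition~\ref{prop:geom}}\label{sec:geom}

We use the following facts about an isotropic log-concave random vector $y$ in $\RR^d$.
\begin{enumerate}[(F1)]
\item (Borell's lemma; see \cite{BGVV}.) If $D$ is symmetric and convex and $\theta=\Pr(y\in D)>\frac12$, then $\Pr(y\notin sD)\le\theta\big(\frac{1-\theta}\theta\big)^{(s+1)/2}$ for $s\ge1$. Consequently $\EE\exp(cN(y)/\EE N(y))\le2$ for every nonzero seminorm $N$.
\item (Paouris \cite{Paouris}.) $\Pr(|y|\ge Cs)\le e^{-s}$ for $s\ge\sqrt d$.
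\item (Klartag \cite{Klartag23}.) The Poincar\'e constant of $y$ is at most $C\log d$. Consequently every $1$-Lipschitz $f$ satisfies $\Pr(|f(y)-\EE f(y)|>s)\le C\exp(-cs/\sqrt{\log d})$.
\item (Letwin \cite[Theorem~1.2]{Letwin}.) $\Var\ip{By}y\le8|B|^2$ for every symmetric matrix $B$.
\item (E.~Milman \cite{Milman}.) If $\mathbf g$ is an independent standard Gaussian vector and $1\le q\le d/\log^2(1+d)$, then $\EE_{\mathbf g}(\EE_y|\ip{\mathbf g}y|^q)^{1/q}\le C\sqrt{qd}\log d$.
\end{enumerate}
Any absolute constant in (F4) would do. In that form, (F3) and (F4) also follow from the recent proofs of the Kannan--Lov\'asz--Simonovits conjecture \cite{BKL,BK}.

We first choose the position. It is a weighted variant of the minimal surface area position, in which the normals are isotropic (see \cite{GP}).

\begin{lemma}\label{lem:position}
Some linear image of $K$ satisfies (i) and $\int\nu\nu^{\mathsf T}d\pi\preceq\frac{18}dI$.
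\end{lemma}

\begin{proof}
For positive definite $Q$, let $\tau_Q(x)=\max\{\ip x\theta-h_K(\theta):\ip{Q\theta}\theta=1\}$ and $v_Q(t)=\mu\{\tau_Q\le t\}$. The function $v_Q$ is log-concave by the Brunn--Minkowski inequality. We have $v_Q(0)=V$ and $v_Q(1)=\mu(K+Q^{1/2}B_2)$. Let $\mathcal Q=\{Q:v_Q(1)=eV\}$, a nonempty bounded set that is closed in the positive definite cone. For $Q\in\mathcal Q$, log-concavity gives $v_Q(t)\le Ve^t$ for $t\notin(0,1)$, and so $v_Q(t)\le Ve^{t+1}$ for all $t$. Therefore
\[V\le\int e^{-\psi(\tau_Q)}d\mu=\int_\RR\psi'(t)e^{-\psi(t)}v_Q(t)\,dt\le3eV\le9V.\]

Define $\Phi(t)=\int_t^\infty e^{-2s}\frac{ds}s$ for $t>0$ and $\Phi(t)=-\int_1^{|t|}e^{s/2}\frac{ds}s$ for $t<0$. Then $t\Phi'(t)=-e^{-\psi(t)}$ and $\Phi\ge-2e^{-\psi}$. The function $\Phi(\tau_Q)$ is integrable, since $v_Q$ is Lipschitz near $0$. Consider
\[\mathcal F(Q)=\frac d{9V}\int\Phi(\tau_Q)\,d\mu-\log\det Q.\]
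If $e^{-2s}Q\preceq Q'\preceq e^{2s}Q$, then $\tau_{Q'}/\tau_Q\in[e^{-s},e^s]$ off $\partial K$. For $0\le s\le1$ this bounds $|\Phi(\tau_{Q'})-\Phi(\tau_Q)|$ by $s$ times an integrable function depending only on $Q$. So $\mathcal F$ is continuous, and we may differentiate under the integral sign. On $\mathcal Q$ we have $\mathcal F(Q)\ge-2d-\log\det Q$, so $\mathcal F$ attains its minimum there. After a linear change of coordinates the minimizer is $I$.

Fix a unit vector $u$. For small $s>0$, monotonicity of $v_Q(1)$ in $Q$ provides $\lambda_s\in[1,(1-s)^{-1}]$ with $Q_s=\lambda_s(I-suu^{\mathsf T})\in\mathcal Q$. Along some sequence $s\to0$ we have $Q_s=I+sE+o(s)$, where $E=\gamma I-uu^{\mathsf T}$ and $\gamma\in[0,1]$. Wherever the maximizer $\nu$ is unique, $\tau_{Q_s}=\tau\cdot(1-\frac s2\ip{E\nu}\nu+o(s))$. Minimality thus gives
\[0\le\frac d{18V}\int w\ip{E\nu}\nu\,d\mu-\tr E\le\frac{\gamma d}2-\frac d{18V}\int w\ip\nu u^2d\mu-\gamma d+1.\]
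Hence $\int w\ip\nu u^2d\mu\le18V/d$, and so $\int\ip\nu u^2d\pi\le18/d$. Finally, integration by parts and the Cauchy--Schwarz inequality give
\[1=\int\psi'(\tau)\ip\nu u\ip xu\,d\pi\le2\sqrt{18/d}\;|\Sigma^{1/2}u|,\]
which proves $\|\Sigma^{-1/2}\|_\op\le9/\sqrt d$.
\end{proof}

In the rest of this section $x$ has law $\pi$, so that $y$ is isotropic and log-concave. Part (iv) follows from (F2).

\begin{proof}[Proof of (ii) and (iii)]
For $v\in\RR^d$ let $S(v)=\EE[\ip vy^2\nu\nu^{\mathsf T}]$, and put
\[N(v)=\|S(v)\|_\op^{1/2}=\sup_{|u|=1}\big(\EE\ip vy^2\ip u\nu^2\big)^{1/2}.\]
This is a seminorm. We claim that $\EE N(y)^2\le C$. The mean of $S(y)$ is $\EE[|y|^2\nu\nu^{\mathsf T}]$, whose operator norm is at most $C$ by Lemma~\ref{lem:position} and (F2). The $(i,j)$ entry of $S(v)$ is $\ip{B_{ij}v}v$, where $B_{ij}=\EE[\nu_i\nu_jyy^{\mathsf T}]$. By duality, (F4) gives $|\EE[f\cdot(yy^{\mathsf T}-I)]|^2\le8\EE f^2$ for every scalar random variable $f$. Therefore
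\[\sum_{i,j}|B_{ij}|^2\le2d\,|\EE\nu\nu^{\mathsf T}|^2+16\sum_{i,j}\EE\nu_i^2\nu_j^2\le52.\]
A second use of (F4) gives $\EE|S(y)-\EE S(y)|^2\le8\cdot52$, which proves the claim.

For a unit vector $v$, split the expectation defining $N(v)$ according to whether $|\ip vy|\le C\log d$. Lemma~\ref{lem:position} and (F1) give $N(v)\le Cd^{-1/2}\log d$, which bounds the Lipschitz constant of $N$. Apply (F3) to $N$ and to the Euclidean norm. Outside a set of $\pi$-measure $\exp(-d^{1/3})$ we obtain
\begin{equation}\label{eq:typical}
N(y)^2\le C_0\qquad\text{and}\qquad\tfrac12\sqrt d\le|y|\le2\sqrt d,
\end{equation}
where $C_0$ is an absolute constant.

Let $\xi_x=d^{-1/2}\nu y^{\mathsf T}$, and let $\mathcal C=d^2\,\EE[\xi_x\otimes\xi_x]$, a positive semidefinite operator on $\RR^{d\times d}$. Let $H$ be spanned by its eigenvectors with eigenvalue at most $8C_0$. The first bound in (ii) is immediate. For a unit $\Theta\in H$ we have $\sqrt d\,|\ip\Theta{\phi_x}|\le|\Theta y|$ and $\EE|\Theta y|^2=1$, so (F1) gives the second bound. If $x$ satisfies \eqref{eq:typical}, then $\frac14\le|\xi_x|^2\le4$ and
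\[8C_0|\xi_x-\phi_x|^2\le\ip{\mathcal C\xi_x}{\xi_x}=\ip{S(y)\nu}\nu\le C_0.\]
This proves (iii).
\end{proof}

\begin{proof}[Proof of (v)]
Let $q=20T$, and take $n=\lceil e^q\rceil$ independent copies $y_1,\dots,y_n$ of $y$. We bound the Gaussian width $\mathcal W=\EE_{\mathbf g}\max_i|\ip{\mathbf g}{y_i}|$ by moments, as is done for random polytopes in \cite{DGT}. By Minkowski's inequality and (F5),
\[\|\mathcal W\|_q\le n^{1/q}\,\EE_{\mathbf g}(\EE_y|\ip{\mathbf g}y|^q)^{1/q}\le C\sqrt{qd}\log d.\]
So $\mathcal W\le C\sqrt{qd}\log d$ except with probability $e^{-q}$. In that case Sudakov's inequality shows that any $d^{0.6}$-separated subset of the sample has at most $\exp(C\mathcal W^2/d^{1.2})\le e^{\sqrt d}$ points.

Call $y_i$ \emph{isolated} if it is farther than $d^{0.6}$ from every other sample point. The isolated points form a separated set. By symmetry, $y_n$ is isolated with probability at most $e^{-q}+e^{\sqrt d}/n\le e^{-19T}$. Fix $y_1,\dots,y_{n-1}$ for which the conditional probability is this small, and let $\cN$ consist of those lying in $CTB_2$. Together with (F2), this gives $\Pr(y\notin D)\le e^{-18T}$. Now (F1) with $s=t/T$ gives (v).
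\end{proof}

\section{Correlations of the lattice: Proof of Lemma~\ref{lem:lattice}}

We use two mean value formulas of Siegel and Rogers \cite{Siegel,Rogers55} (see also \cite{Schmidt57}). Let $s<d$. The expected sum of a nonnegative function $f$ over the linearly independent $s$-tuples in $L$ is $\int f\,d\mu^s$. Its expected sum over the \emph{primitive} $s$-tuples, those that extend to a basis of $L$, is $\prod_{i=0}^{s-1}\zeta(d-i)^{-1}\int f\,d\mu^s$.

\begin{proof}[Proof of Lemma~\ref{lem:lattice}]
Let $\cG$ be the event that every set of at most $k+1$ points of $L\cap\cZ$, at most one of which is outside $\cX$, is linearly independent. Call a linearly independent $s$-tuple in $L\cap\cZ$ \emph{degenerate} if $s\le2k+2$, at most two of its entries are outside $\cX$, and its span contains a further point of $L\cap\cZ$. We claim that the expected number of degenerate tuples is at most $e^{-d/8}$.

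Fix $s$. The tuples in $\cZ^s$ with at most two entries outside $\cX$ have measure at most $s^2d^{3s}(1+\mu(\cZ))^2=e^{o(d)}$. Subtracting the two formulas shows that the non-primitive tuples contribute at most $2^{-d}e^{o(d)}$.

For a primitive degenerate tuple we have $\sum c_ix_i\in\cZ$ for some $\mathbf c\in\mathbb Z^s$ other than $0$ and $\pm e_i$. Let $h=\max|c_i|$. If $h\ge2$, integrate first in a variable whose coefficient is $\pm h$. This bounds the measure of such tuples by $h^{-d}e^{o(d)}$, and the sum over $\mathbf c$ is at most $e^{o(d)}\sum_{h\ge2}(3h)^sh^{-d}=2^{-d}e^{o(d)}$. If $h=1$, then at least two coefficients are $\pm1$, and we integrate first in two such variables. The sharp Young inequality \cite{Beckner}, with all three exponents equal to $3/2$, gives
\[\iint1_\cZ(x)1_\cZ(x')1_\cZ(v\pm x\pm x')\,d\mu(x)\,d\mu(x')\le(3/4)^{d/2}\mu(\cZ)^2\]
for every $v$. So these $\mathbf c$ contribute at most $3^s(3/4)^{d/2}e^{o(d)}$. The claim follows, since $\frac12\log\frac43>\frac18$.

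Let $r\le k$, and consider the tuples $(x,x_1,\dots,x_r)$ of distinct lattice points with $x\in\cZ$ and all $x_i\in\cX$. On $\cG$ they are linearly independent, so their intensity measure restricted to $\cG$ is at most $\mu^{r+1}$. The missing mass is the expected number of linearly independent such tuples, counted on the complement of $\cG$. Suppose that $\cG$ fails because of a dependent set $S$. Then any such tuple can be extended by points of $S$ to a basis of their joint span, with a point of $S$ left over. It is therefore an initial segment of a degenerate tuple. So the missing mass is at most $e^{-d/8}$.

The case $r=0$ lets us define $\QQ_x$ by disintegration. For almost every $x$ it is $k$-dominated, and $\int_\cZ\eta_k(\QQ_x)\,d\mu(x)\le(k+1)e^{-d/8}$. Markov's inequality proves the assertion about $\QQ_x$. The same argument with $x$ omitted proves the first assertion.
\end{proof}

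\section{Constructing the matrix: Proof of Proposition~\ref{prop:beta}}\label{sec:rule}

Set
\[J=\lceil\log\log d\rceil,\qquad M=\log^3d,\qquad\Gamma=\big\lceil\exp\big((\log d)^{2/3}\big)\big\rceil,\qquad p=2\lceil d^{0.9}\rceil.\]
We will often use that $M$, $e^\ell$, and $16^{J^2}$ are all $\Gamma^{o(1)}$, while $\Gamma^J=d^{o(1)}$. For $x\in\cX$ put $a_x=\max(1,\tau(x))$ and $\hat\phi_x=\phi_x/|\phi_x|^2$.

Give each point an independent uniform \emph{mark} in $Y_0=[0,1)$. We write $z$ for a marked point, keep the letter $\mu$ for the product measure, and write $z\in Y$ when the mark of $z$ lies in $Y$. Marking affects neither domination nor $\eta_k$. Let $\cP_j$ be the partition of $Y_0$ into $16^j$ equal intervals. For $b\in\cP_j$ with $j\ge1$, let $b^+\in\cP_{j-1}$ be the interval containing $b$. A \emph{region} is a union $Y$ of intervals of $\cP_J$, and $|Y|$ is its length.

Let $g^0$ be the odd function with $g^0(s)=\max\big(0,\min(s-\frac12,2\log^2d-s)\big)$ for $s\ge0$. It is $1$-Lipschitz, vanishes on $[-\frac12,\frac12]$, and satisfies $|g^0(s)-s|\le\frac12$ for $|s|\le\log^2d$. Fix a probability density $\kappa$ with finite first moment whose Fourier transform is supported in $[-1,1]$. Let $g$ be the convolution of $g^0$ with $\Gamma\kappa(\Gamma\,\cdot)$. Then
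\begin{equation}\label{eq:g}
|g-g^0|\le C/\Gamma,\qquad g(s)=\int_{-\Gamma}^\Gamma e^{\ii st}\hat g(t)\,dt,\qquad\int|\hat g|\le\Gamma^2.
\end{equation}
For $X\in H$ and $j\ge1$ let
\[F_j(z,X)=-2^{-j}a_z\,g\big(2^j\ip X{\phi_z}/a_z\big),\]
and define $F_j^0$ in the same way from $g^0$. Both are bounded by $M$. In words, $F_j$ is the push that cancels the disturbance $\ip X{\phi_z}$ when that disturbance is large.

\subsection*{The rule}
Given $\omega$, we define matrices $\alpha_j(Y)$ for all regions $Y$ by recursion on $j=0,\dots,J$. Write $\beta_j(Y)=\sum_{i\le j}\alpha_i(Y)$, with $\beta_{-1}(Y)=0$. In round $0$ put $f_{0,Y}(z)=\tilde f_{0,Y}(z)=a_z-\tau(z)$. In round $j\ge1$, for $z\in b\in\cP_j$, put
\begin{align*}
X_b(Y)&=\beta_{j-1}(Y\setminus b)-\beta_{j-2}(Y\setminus b^+),\\
f_{j,Y}(z)&=F_j(z,X_b(Y)),\\
\tilde f_{j,Y}(z)&=\frac M{\Gamma^2}\sum_{i=1}^{\Gamma^2}\sign\big(f_{j,Y}(z)/M-U_{z,j,Y,i}\big).
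\end{align*}
The variables $U_{z,j,Y,i}$ are independent and uniform on $[-1,1]$. We call them the \emph{coins} of $z$ for round $j$. In every round, set
\begin{equation}\label{eq:alpha}
\alpha_j(Y)=\sum_{z\in\omega,\ z\in Y}\tilde f_{j,Y}(z)\hat\phi_z-\int_{z\in Y}f_{j,Y}(z)\hat\phi_z\,d\mu(z).
\end{equation}
The output is $\beta(\omega)=\beta_J(Y_0)$.

By induction, $\alpha_j(Y)$ depends only on the points in $Y$ and on their coins for rounds at most $j$. In particular, \emph{$X_b(Y)$ does not depend on the points in $b$.} This is the purpose of the marks. The purpose of the coins, which replace $f_{j,Y}$ by a close unbiased approximation, will appear in Section~\ref{sec:transfer}.

We also run the rule on $\omega\cup\{z_0\}$, where $z_0$ is a fixed marked point called the \emph{root}. Then $\alpha_j^\circ(Y)$ denotes \eqref{eq:alpha} with the summand $z=z_0$ deleted, and $\beta_j^\circ$ and $X_b^\circ$ are the corresponding combinations of the $\alpha_i^\circ$. If there is no root, $\alpha_j^\circ=\alpha_j$.

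Call $(j,Y)$ a \emph{node} if $Y$ is obtained from $Y_0$ by removing at most $J-j$ intervals of $\cP_0\cup\dots\cup\cP_J$. There are $\Gamma^{o(1)}$ nodes. If $(j,Y)$ is a node and $b\in\cP_j$, then $X_b(Y)$ is a signed sum of terms $\alpha_i(Y')$ over nodes $(i,Y')$ with $i<j$.

For a random $X\in H$ define
\[\|X\|_{(r)}=\sup_{2\le q\le r}\ \sup_{|\Theta|=1}q^{-1/2}\|\ip X\Theta\|_q.\]
By Markov's inequality, $|\ip X\Theta|>e\sqrt q\,\|X\|_{(r)}|\Theta|$ has probability at most $e^{-q}$ for $2\le q\le r$. The next two sections prove the following estimate.

\begin{lemma}\label{lem:stable}
Let $\QQ$ be nearly Poisson, and run the rule with or without a root. Let $(j,Y)$ be a node and $Y'\subset Y$, where either $Y'=\emptyset$ or $(j,Y')$ is a node. Then, with respect to $\QQ$,
\[\|\alpha_j^\circ(Y)-\alpha_j^\circ(Y')\|_{(p)}\le C\eps\,8^{-j}|Y\setminus Y'|^{1/2}.\]
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{prop:beta}]
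With no root, the lemma gives $\|\beta\|_{(p)}\le C\eps$, which proves (a).

For (b), let $z_0$ be $x$ with any fixed mark, and let $b_j\in\cP_j$ contain that mark. Put $X_j=X_{b_j}(Y_0)=X_{b_j}^\circ(Y_0)$ and $\rho=\beta_J^\circ(Y_0)-\beta_{J-1}^\circ(Y_0\setminus b_J)$. The sum of the $X_j$ telescopes, so $\beta_J^\circ(Y_0)=X_1+\dots+X_J+\rho$. Since $\ip{\hat\phi_x}{\phi_x}=1$,
\[\tau(x)+\ip{\beta_J(Y_0)}{\phi_x}=a_x+\sum_{j=1}^J\big(\tilde f_{j,Y_0}(z_0)+\ip{X_j}{\phi_x}\big)+\ip\rho{\phi_x}.\]
The lemma gives $\|X_j\|_{(p)}\le C\eps$ and $\|\rho\|_{(p)}\le C\eps4^{-J}\le C\eps/\log d$. Use these bounds with $q=10\log d$, and apply Hoeffding's inequality to the coins of $z_0$. Except with probability $d^{-5}$, we have for all $j$
\[|\ip\rho{\phi_x}|\le\tfrac14,\qquad|\ip{X_j}{\phi_x}|\le\log d,\qquad|\tilde f_{j,Y_0}(z_0)-F_j(z_0,X_j)|\le\Gamma^{-1/2}.\]
As $2^J\le\log d$, the second bound gives $|F_j^0(z_0,X_j)+\ip{X_j}{\phi_x}|\le2^{-j-1}a_x$. By \eqref{eq:g}, we conclude that $\tau(x)+\ip{\beta_J(Y_0)}{\phi_x}\ge a_x/2-\frac14-o(1)>0$.
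\end{proof}

\section{The Poisson case of Lemma~\ref{lem:stable}}\label{sec:poisson}

Let $\Pi$ be the Poisson process on $\cX$ with intensity $\mu$. Together with their marks and coins, its points form a Poisson process on a larger space, whose intensity we still call $\mu$. Proposition~\ref{prop:geom} and \eqref{eq:mupi} give, for each unit $\Theta\in H$,
\begin{gather}
\int_\cX w\ip\Theta{\phi_x}^2d\mu\le C\eps^2,\qquad e^{-2\ell}\le e^{-2a_x}\le w(x)\le d^{3/2}\quad(x\in\cX),\label{eq:cov}\\
\int_\cX\exp\big(c\sqrt d\,|\ip\Theta{\phi_x}|\big)\,d\mu\le d^3.\label{eq:exp}
\end{gather}
For a bounded function $u$ on the larger space, let $\cS(u)=\sum_{z\in\Pi}u(z)\hat\phi_z-\int u\hat\phi\,d\mu$.

\begin{lemma}\label{lem:sum}
Let $|u|\le\Gamma$, let $\Theta\in H$ be a unit vector, and let $\cV=\int u^2\ip\Theta\phi^2d\mu$. For $2\le q\le d^{0.95}$,
\[\|\ip{\cS(u)}\Theta\|_q\le C\sqrt q\,\big(\cV^{1/2}+d^{-0.01}\big).\]
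If $u$ is supported on an interval $b$ of marks and is random, but independent of the points in $b$, then the same holds with $\|\cV\|_q$ in place of $\cV$.
\end{lemma}

\begin{proof}
Put $h=u\ip\Theta{\hat\phi}$ and $Z=\sqrt d\,|\ip\Theta\phi|$. For $|\lambda|\le d^{0.49}$ we have $|\lambda h|\le d^{-0.005}Z$. By the exponential formula for Poisson processes and \eqref{eq:exp},
\[\log\EE e^{\lambda\ip{\cS(u)}\Theta}=\int(e^{\lambda h}-1-\lambda h)\,d\mu\le64\lambda^2\cV+\int_{Z>d^{0.005}}e^{cZ/2}d\mu\le64\lambda^2\cV+1.\]
Taking $|\lambda|=\min(\sqrt{q/\cV},d^{0.49})$ bounds the $L^q$ norm by $C(\sqrt{q\cV}+qd^{-0.49})$, which suffices. For the last assertion, condition on everything outside $b$.
\end{proof}

Call a tuple $(z_1,\dots,z_r)$ \emph{$R$-spread} if $r\le R$ and $|\sum t_i\phi_{z_i}|\le3\sqrt R$ whenever all $|t_i|\le1$.

\begin{lemma}\label{lem:spread}
For $r\le R\le d^{0.95}$, the $r$-tuples that are not $R$-spread have $\mu^r$-measure at most $\exp(-Rd^{0.02})$.
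\end{lemma}

\begin{proof}
By convexity it suffices to consider signs $t_i=\pm1$. Fix them, let $S_n=\sum_{i\le n}t_i\phi_{z_i}$, and put $Z_n=\sqrt d\,|\ip{S_{n-1}}{\phi_{z_n}}|/|S_{n-1}|$, with $Z_n=0$ if $S_{n-1}=0$. Then $|S_n|\le(|S_{n-1}|^2+4)^{1/2}+Z_n/\sqrt d$. By induction, $|S_r|\le2\sqrt r+\sum_nZ_n/\sqrt d$. Integrating one variable at a time, \eqref{eq:exp} gives $\int\exp(c\sum_nZ_n)\,d\mu^r\le d^{3r}$. So the measure in question is at most $2^rd^{3r}\exp(-c\sqrt{dR})$, and $\sqrt{dR}\ge Rd^{0.025}$.
\end{proof}

The next lemma says that a random matrix with Gaussian-type moments is very unlikely to disturb many points at once. Write $E_X(x)=\min(\exp|\ip X{\phi_x}|,d)$.

\begin{lemma}\label{lem:empirical}
Let $r\le d^{0.95}$ be a positive integer and let $\|X\|_{(r\log^2d)}\le1$. Let $\lambda\le d^3\mu$ be a measure on $\cX$ of mass at most $1$. Then $\|\int E_X\,d\lambda\|_r\le C$.
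\end{lemma}

\begin{proof}
The $r$th moment equals $\int\EE\prod_iE_X(x_i)\,d\lambda^r$. The tuples that are not $r$-spread contribute at most $d^{4r}\exp(-rd^{0.02})\le1$. For a spread tuple, the product is at most the sum over all $2^r$ choices of signs of $\min(e^Z,d^r)$, where $Z=\ip X{\sum\pm\phi_{x_i}}$. We have $\|Z\|_q\le3\sqrt{qr}$ for $2\le q\le r\log^2d$. Taking $q=t^2/(9e^2r)$ gives $\Pr(Z>t)\le e^{2-t^2/(9e^2r)}$ for $0\le t\le r\log d$. Hence
\[\EE\min(e^Z,d^r)\le1+\int_0^{r\log d}e^t\Pr(Z>t)\,dt\le C^r.\qedhere\]
\end{proof}

\begin{lemma}\label{lem:variance}
Let $1\le j\le J$ and $\sigma\ge1/\Gamma$, and let $r\le d^{0.95}$ be a positive integer. Suppose that, in the norm $\|\cdot\|_{(r\log^2d)}$, both $X$ and $X'$ have size at most $4^{-j}/100$ and $X-X'$ has size at most $\sigma$. Put $\Delta(x)=F_j^0(x,X)-F_j^0(x,X')$. Then, for each unit $\Theta\in H$,
\[\Big\|\int_\cX\Delta^2\ip\Theta\phi^2d\mu\Big\|_r\le C\eps^2\sigma^22^{-14j}.\]
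\end{lemma}

\begin{proof}
Let $E_1,E_2,E_3$ be the functions $E_{(\cdot)}$ associated with $(X-X')/\sigma$, with $100\cdot4^jX$, and with $100\cdot4^jX'$. Since $|\Delta|\le\min(|\ip{X-X'}\phi|,2M)$, we have $\Delta^4\le24\sigma^4E_1$. If $\Delta(x)\ne0$, then $|\ip X{\phi_x}|$ or $|\ip{X'}{\phi_x}|$ exceeds $2^{-j-1}a_x$. In that case
\[E_2+E_3\ge\min\big(\exp(50\cdot2^ja_x),d\big)\ge e^{4a_x}2^{28j}.\]
So $\Delta^2e^{2a_x}\le C\sigma^22^{-14j}(E_1+E_2+E_3)$ everywhere. By \eqref{eq:cov}, Lemma~\ref{lem:empirical} applies to $\lambda=w\ip\Theta\phi^2\mu/(C\eps^2)$, and the integral to be estimated is at most $C\eps^2\int\Delta^2e^{2a_x}d\lambda$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:stable} for $\omega=\Pi$]
Put $p_j=p\lceil\log^2d\rceil^{J-j}\le d^{0.91}$. We show by induction on $j$ that, for all regions $Y'\subset Y$ and with $W=Y\setminus Y'$,
\begin{equation}\label{eq:induct}
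\|\alpha_j^\circ(Y)-\alpha_j^\circ(Y')\|_{(p_j)}\le C_1\eps\,8^{-j}|W|^{1/2}.
\end{equation}
We may assume $W\ne\emptyset$, so that $|W|\ge16^{-J}=\Gamma^{-o(1)}$. For $j=0$ the difference is $\cS(1_W\cdot(a-\tau))$, and $(a-\tau)^2\le Cw$. Lemma~\ref{lem:sum} and \eqref{eq:cov} give \eqref{eq:induct} with an absolute constant $C_1$, which we now fix.

Let $j\ge1$. We first replace $\tilde f_{j,Y}$ by a simpler function. For $z\in b\in\cP_j$, the difference $\tilde f_{j,Y}(z)-F_j^0(z,X_b^\circ(Y))$ is bounded by $2M$ and has three sources.
\begin{itemize}
\item The coins contribute a term whose mean square over the coins is at most $M^2/\Gamma^2$.
\item Replacing $g$ by $g^0$ contributes at most $C\ell/\Gamma$.
\item The root contributes at most $CJM|\ip{\phi_{z_0}}{\phi_z}|$. By \eqref{eq:exp}, this is at most $d^{-1/3}$ outside a set of measure $\exp(-d^{0.1})$.
\end{itemize}
By \eqref{eq:cov}, this difference always has $\cV\le\Gamma^{-2+o(1)}$ in Lemma~\ref{lem:sum}. Writing $u_{b,Y}=F_j^0(\cdot,X_b^\circ(Y))$ and summing over $b$, we obtain
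\[\Big\|\alpha_j^\circ(Y)-\sum_{b\in\cP_j}\cS(1_{b\cap Y}u_{b,Y})\Big\|_{(p_j)}\le\Gamma^{-1/2},\]
and likewise for $Y'$. It therefore remains to estimate
\begin{equation}\label{eq:split}
\sum_{b\in\cP_j}\Big(\cS(1_{b\cap W}u_{b,Y})+\cS\big(1_{b\cap Y'}(u_{b,Y}-u_{b,Y'})\big)\Big).
\end{equation}
We have $X_b^\circ(Y)=\alpha_{j-1}^\circ(Y\setminus b)+\beta_{j-2}^\circ(Y\setminus b)-\beta_{j-2}^\circ(Y\setminus b^+)$. So the induction hypothesis gives
\begin{align*}
\|X_b^\circ(Y)\|_{(p_{j-1})}&\le C_1\eps(8^{1-j}+2\cdot4^{1-j})\le12C_1\eps4^{-j}\le4^{-j}/100,\\
\|X_b^\circ(Y)-X_b^\circ(Y')\|_{(p_{j-1})}&\le4C_1\eps|W|^{1/2}.
\end{align*}
The first bound also holds for $Y'$. Apply Lemma~\ref{lem:variance} with $r=p_j$ to each of the two terms in \eqref{eq:split}. For the first take $X'=0$ and $\sigma=12C_1\eps$, and note that integrating over the marks gives a factor $|b\cap W|\le|W|$. For the second take $\sigma=4C_1\eps|W|^{1/2}$. By Lemma~\ref{lem:sum}, each term has $\|\cdot\|_{(p_j)}$ norm at most $CC_1\eps^22^{-7j}|W|^{1/2}+Cd^{-0.01}$. There are $16^j$ intervals $b$, so the left side of \eqref{eq:induct} is at most
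\[CC_1\eps^28^{-j}|W|^{1/2}+3\Gamma^{-1/2}.\]
For small $\eps$ and large $d$, this proves \eqref{eq:induct}.
\end{proof}

\section{Nearly Poisson processes: Proof of Lemma~\ref{lem:stable}}\label{sec:transfer}

We show that the moments in Lemma~\ref{lem:stable} barely change when $\Pi$ is replaced by a nearly Poisson process. If $\QQ$ is $n$-dominated and $r\le n$, disintegration gives sub-probability measures $\QQ_{\bz}$, indexed by $r$-tuples $\bz$, such that
\[\int\sum_{\bz\in\omega^{(r)}}\Psi(\bz,\omega\setminus\bz)\,d\QQ(\omega)=\iint\Psi(\bz,\omega)\,d\QQ_{\bz}(\omega)\,d\mu^r(\bz).\]
Comparing the measures $\QQ_\bz^{(s)}$ with $\QQ^{(r+s)}$ shows that almost every $\QQ_\bz$ is $(n-r)$-dominated, and that
\begin{equation}\label{eq:palm}
\int\eta_{n-r}(\QQ_\bz)\,d\mu^r(\bz)\le\eta_n(\QQ).
\end{equation}
If $\QQ$ is the law of $\Pi$, then $\QQ_\bz=\QQ$ by the Mecke formula.

For $-1\le j\le J$ let $R_j=\Gamma^{12(J-j)}p$. For $j\ge0$ let $m_j=\Gamma^3R_j$ and $k_j=m_0+\dots+m_j$, and put $k_{-1}=0$. All these numbers are at most $d^{0.91}$. A \emph{form of level $j$} is an expression
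\[\Lambda=\sum_{\text{nodes }(i,Y),\ i\le j}\ip{\Theta_{i,Y}}{\alpha_i(Y)},\qquad\Theta_{i,Y}\in H,\quad|\Theta_{i,Y}|\le\sqrt{R_j}.\]
Write $\Lambda=\Lambda'+\Lambda''$, where $\Lambda'$ collects the terms with $i=j$. For a function $\Psi$ of the marked points and their coins, let $\overline\Psi$ be its average over the coins. Given $\QQ$ and a fixed tuple $\bz$ of distinct marked points, put
\[\Err(\Psi)=\Big|\int\overline\Psi(\omega\cup\bz)\,d\QQ(\omega)-\EE\,\overline\Psi(\Pi\cup\bz)\Big|.\]

\begin{lemma}\label{lem:transfer}
There is an absolute constant $C_2$ with the following property. Let $\Lambda$ be a form of level $j$, let $\bz$ be $R_j$-spread, let $\QQ$ be $k_j$-dominated, and put $\eta=\eta_{k_j}(\QQ)$. Then
\begin{equation}\label{eq:char}
\Err(e^{\ii\Lambda})\le e^{-R_j}+d^{C_2k_j}\eta.
\end{equation}
If $j\ge0$ and $0\le n\le m_j$, then also
\begin{equation}\label{eq:mom}
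\Err\big((\Lambda')^ne^{\ii\Lambda''}\big)\le e^{-m_j}+\tfrac15d^{C_2k_j}\eta.
\end{equation}
The bound \eqref{eq:mom} remains true if the summands belonging to points of $\bz$ are deleted from $\Lambda'$.
\end{lemma}

\begin{proof}
For $j=-1$ we have $\Lambda=0$, and \eqref{eq:char} holds because the mass of $\QQ$ is $1-\eta$. Let $j\ge0$, assume \eqref{eq:char} at level $j-1$, and write $m=m_j$.

\emph{Proof of \eqref{eq:mom}.} Substitute \eqref{eq:alpha} into $(\Lambda')^n$ and expand. Each of the $n$ factors chooses a node $(j,Y)$, together with a point of $\bz$, a point of $\omega$, or an integration variable. Group the terms according to the tuple $\bz'\in\omega^{(r)}$, $r\le n$, of distinct points of $\omega$ that occur. Denote the tuple of integration variables by $\bz''$.

Suppose $j\ge1$. Expand each $\tilde f_{j,Y}(z)$ as a sum of $\Gamma^2$ signs, and average over the coins for round $j$. Neither $\Lambda''$ nor any $f_{j,Y}$ depends on these coins. The signs are conditionally independent, have square $1$, and have mean $f_{j,Y}(z)/M$. So each product of signs becomes a product of factors $f_{j,Y}(z)/M$ in which \emph{each pair $(z,Y)$ occurs at most $\Gamma^2$ times}. Now insert the Fourier representation \eqref{eq:g} into every factor $f_{j,Y}(z)$. After multiplying by $e^{\ii\Lambda''}$, we obtain a superposition of functions $e^{\ii\tilde\Lambda}$, where
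\begin{equation}\label{eq:newform}
\tilde\Lambda=\Lambda''+\sum_{Y}\sum_{b\in\cP_j}\Big\langle X_b(Y),\sum_{z\in b}t_{z,Y}\phi_z\Big\rangle,\qquad|t_{z,Y}|\le2^J\Gamma^3.
\end{equation}
Here $(j,Y)$ runs over nodes, and $z$ runs over the entries of $\bz$, $\bz'$, and $\bz''$. If $j=0$, the pushes are deterministic and we simply have $\tilde\Lambda=0$. In both cases,
\begin{equation}\label{eq:expand}
\overline{(\Lambda')^ne^{\ii\Lambda''}}(\omega\cup\bz)=\sum_{r\le n}\ \sum_{\bz'\in\omega^{(r)}}\int\overline{e^{\ii\tilde\Lambda}}(\omega\cup\bz)\,d\varrho_{\bz'},
\end{equation}
where $\varrho_{\bz'}$ is a complex measure on the remaining choices that does not depend on $\omega$.

Each factor involves at most $d^C$ discrete choices, a coefficient of size at most $d^C$, and integrals against measures of mass at most $d^3$. So $\varrho_{\bz'}$ has total variation at most $d^{Cm}$. By Lemma~\ref{lem:spread}, the part of it on which $\bz''$ is not $m$-spread has total variation at most $d^{Cm}\exp(-md^{0.02})$.

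Integrate \eqref{eq:expand} with respect to $\QQ$ and with respect to the law of $\Pi$. In both cases the sum over $\bz'$ becomes an integral against $\mu^r$. The integrand is the mean of $\overline{e^{\ii\tilde\Lambda}}(\omega\cup\bz'\cup\bz)$, under $\QQ_{\bz'}$ in the first case and under the law of $\Pi$ in the second. These means are bounded by $1$. So the terms in which $\bz'$ or $\bz''$ is not $m$-spread contribute at most $d^{Cm}\exp(-md^{0.02})$.

In every other term, the three tuples $\bz,\bz',\bz''$ are all $m$-spread. Each innermost sum in \eqref{eq:newform} then has norm at most $9\cdot2^J\Gamma^3\sqrt m$. There are $\Gamma^{o(1)}$ pairs $(Y,b)$, so all coefficients of $\tilde\Lambda$ have norm at most $\Gamma^4\sqrt m\le\sqrt{R_{j-1}}$. Thus $\tilde\Lambda$ is a form of level $j-1$. Moreover, $\bz\cup\bz'$ is $R_{j-1}$-spread, and $\QQ_{\bz'}$ is $k_{j-1}$-dominated. The induction hypothesis and \eqref{eq:palm} give
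\[\Err\big((\Lambda')^ne^{\ii\Lambda''}\big)\le d^{Cm}\Big(\exp(-md^{0.02})+e^{-R_{j-1}}+d^{C_2k_{j-1}}\eta\Big).\]
Since $R_{j-1}=\Gamma^9m$ and $k_j=k_{j-1}+m$, this proves \eqref{eq:mom} with $C_2=C+1$. Deleting the summands of $\bz$ from $\Lambda'$ only removes terms from the expansion.

\emph{Proof of \eqref{eq:char}.} We first bound $\Lambda'(\Pi\cup\bz)$. Fix a node $(j,Y)$ and an interval $b\in\cP_j$. The terms of \eqref{eq:alpha} coming from $\Pi$ and from the integral, restricted to $b$, form a sum to which Lemma~\ref{lem:sum} applies with $\cV\le CM^2e^{2\ell}$. The terms coming from $\bz$ have total norm at most $24M\sqrt{R_j}$, because $\bz$ is $R_j$-spread. Summing over nodes and intervals gives
\[\|\Lambda'(\Pi\cup\bz)\|_m\le\Gamma^{o(1)}\big(\sqrt{R_jm}+R_j\big)\le m/\Gamma.\]
Hence $\EE\Lambda'(\Pi\cup\bz)^m/m!\le e^{-m}$. As $m$ is even, Taylor's theorem gives
\[\Big|e^{\ii\Lambda}-\sum_{n<m}\frac{(\ii\Lambda')^n}{n!}e^{\ii\Lambda''}\Big|\le\frac{(\Lambda')^m}{m!}.\]
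Apply \eqref{eq:mom} to each term of the sum. Apply it also to the remainder, taking the lower-level coefficients to be zero. We obtain
\[\Err(e^{\ii\Lambda})\le(e+1)\big(e^{-m}+\tfrac15d^{C_2k_j}\eta\big)+2e^{-m},\]
which implies \eqref{eq:char}.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:stable}]
We may assume $Y'\ne Y$. Let $\bz$ consist of the root, or be empty if there is none; in either case it is $R_j$-spread. For a unit $\Theta\in H$ and an even $q\le p$, apply \eqref{eq:mom} to
\[\Lambda'=\ip\Theta{\alpha_j^\circ(Y)-\alpha_j^\circ(Y')},\qquad\Lambda''=0,\qquad n=q.\]
The $q$th moments of $\Lambda'$ under $\QQ$ and under the law of $\Pi$ differ by at most
\[e^{-\Gamma^3p}+d^{C_2k}e^{-d/20}\le\Gamma^{-q}.\]
The right side of \eqref{eq:induct} is at least $1/\Gamma$. So \eqref{eq:induct} gives $\|\Lambda'\|_{L^q(\QQ)}\le2C_1\eps8^{-j}|Y\setminus Y'|^{1/2}\sqrt q$. For other $q\in[2,p]$, round up to an even integer and use that $\QQ$ has mass at most $1$.
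\end{proof}

\end{document}
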